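\documentclass[12pt]{report}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\def\PP{\mathbb{P}}
\def\AA{\mathbb{A}}
\def\OO{\mathcal{O}}
\def\sM{\mathcal{M}}
\def\sU{\mathcal{U}}
\def\sK{\mathcal{K}}
\def\sL{\mathcal{L}}
\def\sN{\mathcal{N}}
\def\sR{\mathcal{R}}
\def\II{\mathrm{II}}
\def\ev{\mathrm{ev}}
\def\gr{\mathrm{gr}}
\DeclareMathOperator\Hom{Hom}
\DeclareMathOperator\Aut{Aut}
\DeclareMathOperator\Spec{Spec}
\DeclareMathOperator\Pic{Pic}
\DeclareMathOperator\GL{GL}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thm*}{Theorem}
\theoremstyle{definition}
\newtheorem*{defn}{Definition}

\title{Recognition of cominuscule homogeneous varieties\\
by their minimal rational tangents\\ in every characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

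\begin{document}
\maketitle

\begin{abstract}
Ngaiming Mok showed that an irreducible compact Hermitian symmetric space is
determined, among complex Fano manifolds of Picard number $1$, by its variety of
minimal rational tangents at a general point. We prove the corresponding theorem
for all cominuscule homogeneous varieties over any algebraically closed field,
for families of rational curves with finite birational tangent map. There is no
restriction on the characteristic. In characteristic $p$ the tangent directions
of a family of curves do not determine its formal arcs, so the classical
differential-geometric proof breaks down. We replace it by a highest weight
argument which shows that the arcs are straight to all orders at once. The
resulting formal coordinates are then shown to be rational functions.
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\chapter{Introduction}

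\section{Overview of the recognition problem}

\subsection{The theorem of Mok}

Let $X$ be a Fano variety of Picard number $1$ with a covering family of
rational curves of minimal degree. The directions of the curves through a
general point $x$ fill a subvariety of $\PP T_{X,x}$, the variety of minimal
rational tangents (VMRT). A guiding question of the theory developed by Hwang
and Mok is how much of $X$ this subvariety remembers. It first arose in their
proof that Hermitian symmetric spaces are rigid under K\"ahler
deformation~\cite{HM98}, where the central fibre of a family has to be
identified from its VMRT. Mok later showed that no family is needed~\cite{Mok}.

\begin{thm*}[Mok]
Let $X$ be a complex Fano manifold of Picard number $1$, and $S$ an irreducible
compact Hermitian symmetric space. If the VMRT of $X$ at a general point is
projectively equivalent to that of $S$, then $X\simeq S$.
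\end{thm*}

Mok also treated homogeneous contact manifolds, and Hong and Hwang~\cite{HH}
treated all $G/P$ associated with a long simple root. In the Hermitian symmetric
case the proof has three steps.
\begin{enumerate}
\item The VMRT defines a reductive $G$-structure on an open subset of $X$. The
second fundamental form of the VMRT is constant along a general curve of the
family, and this extends the structure in codimension one.
\item The structure has finitely many curvature tensors. They vanish, because
of the negativity of the corresponding bundles along rational
curves~\cite{HM97}. The structure is therefore locally flat.
\item A flat chart is continued to a global isomorphism, by Ochiai's
theorem~\cite{Ochiai} or by the Cartan--Fubini extension theorem~\cite{HM01}.
\end{enumerate}

\subsection{The obstacle in positive characteristic}

Over a field of characteristic $p>0$, the place of Hermitian symmetric spaces is
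taken by cominuscule homogeneous varieties. Steps 2 and 3 both rest on solving
differential equations, and they do not survive the change. For instance, let
$Z\subset\PP V$ be a projective variety and $h:V\to V$ any homogeneous
polynomial map of degree $p$. The curves
\[ s\longmapsto y+sz+s^p\,h(z),\qquad y\in V,\quad [z]\in Z, \]
have exactly the same tangent directions, at every point, as the straight lines
with directions in $Z$. No invariant built from the field of tangent cones can
tell the two families apart.

Gutt~\cite{Gutt} responded by working with formal arcs of infinite order. He
proved an extension theorem in all characteristics whose hypothesis is a formal
isomorphism matching the arcs. He then deduced the rigidity of cominuscule
varieties under smooth projective degeneration, for $p$ above a bound depending
on the variety and on a projective embedding. In that application the formal
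isomorphism is obtained by specialising from the homogeneous generic fibre. For
a variety which is not given as a limit of homogeneous ones, this source of
information is absent. We know of no earlier version of Mok's theorem in
positive characteristic.

\section{Main results}

Let $k$ be an algebraically closed field of any characteristic, and $S$ a
cominuscule homogeneous variety of dimension $n\ge2$. The tangent directions of
lines through a point of $S$ form a subvariety $Z\subset\PP V$, where $V$ is the
tangent space. The pairs $(S,Z)$ are listed in Table~\ref{tab}.

\begin{table}[ht]
\begin{center}
\begin{tabular}{l|l}
$S$ & $Z\subset \PP V$\\ \hline
Grassmannian $\mathrm{Gr}(a,a+b)$ & Segre variety $\PP^{a-1}\times\PP^{b-1}$\\
quadric $Q^n$, $n\ge3$ & quadric $Q^{n-2}\subset\PP^{n-1}$\\
Lagrangian Grassmannian $\mathrm{LG}(r,2r)$ & Veronese variety $v_2(\PP^{r-1})$\\
spinor variety $\mathrm{OG}(r,2r)$ & $\mathrm{Gr}(2,r)$, Pl\"ucker embedding\\
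Cayley plane & $\mathrm{OG}(5,10)\subset\PP^{15}$\\
Freudenthal variety & Cayley plane in $\PP^{26}$
\end{tabular}
\end{center}
\caption{The models and their varieties of line tangents.}\label{tab}
\end{table}

Let $X$ be a nonsingular projective variety with generic point $\eta$, and $\sM$
an irreducible component of its space of rational curves. Write $\sM_{1,\eta}$
for the space of $\sM$-curves with a marked point at $\eta$.

\begin{defn}
The family $\sM$ is \emph{modelled on $S$} if:
\begin{enumerate}
\item $\sM_{1,\eta}$ is nonempty, and its curves are unramified at the marked
point;
\item the tangent map $\sM_{1,\eta}\to\PP T_{X,\eta}$ is finite, and birational
onto its image;
\item over an algebraic closure of $k(X)$, this image becomes projectively
equivalent to $Z\subset\PP V$. In particular $\dim X=n$.
\end{enumerate}
\end{defn}

In characteristic zero, the first two conditions hold for every dominating
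family of minimal degree, by~\cite{Kebekus} and~\cite{HM04}. In any
characteristic they hold for a dominating family of lines in a projective
embedding.

\begin{thm*}[Theorem~\ref{thm:recognition}]
A nonsingular projective variety of Picard number $1$ which carries a family of
rational curves modelled on $S$ is isomorphic to $S$. The isomorphism takes the
family to the family of lines.
\end{thm*}

Thus Mok's theorem holds in all characteristics. This includes odd quadrics and
Lagrangian Grassmannians in characteristic $2$, where the isotropy
representation is reducible. We do not assume that $X$ is simply connected,
separably rationally connected, or liftable to characteristic zero.
Corollary~\ref{cor:lines} restates the result for varieties covered by lines.

Chapter~\ref{chap:tools} attaches to a pointed curve and a formal chart a power
series, its \emph{germ}, which records the arcs of all nearby curves.

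Chapter~\ref{chap:flat} contains the main new result, Theorem~\ref{thm:flat}: in
suitable formal coordinates all the arcs are straight lines. The proof computes
no curvature tensors and no cohomology of Lie algebras. If the germ could not be
straightened, the Lie--Kolchin theorem would give a nonzero function of germs
which is an eigenvector for a large solvable group. Letting the curve vary
through a fixed point shows that its weight is dominant. Letting the point vary
along a fixed curve then makes it a section of a line bundle of negative degree
on $\PP^1$, so it is zero. Obstructions of every order, including those caused
by Frobenius, disappear together.

Three ingredients here are borrowed. The constancy of the second fundamental
form along a curve is Mok's idea~\cite{Mok}. The use of rational curves to kill
structure functions goes back to~\cite{HM97}. The use of infinite order arcs and
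of closed orbits of a pro-unipotent group is Gutt's~\cite{Gutt}.

Chapter~\ref{chap:rec} passes from the formal statement to the global one. For
the flat model there is a direct route, which avoids the general extension
theorem: a function on $X$ is rational in each flat coordinate separately, and
is therefore rational. The final removal of ramification follows the pattern
of~\cite{HM01}.

\section{Further directions}

Our results have three limits. First, we say nothing when the tangent map is
inseparable or has degree greater than one. Second, we do not reach the
non-cominuscule varieties of~\cite{Mok,HH}. There $Z$ spans a proper
distribution, and one would first have to control its brackets in
characteristic $p$. Third, the theorem identifies the special fibre of a
degeneration of $S$ once its VMRT is known, but it does not itself prove that
the VMRT stays unchanged.

\section{Conventions and notation}

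Varieties are integral schemes of finite type over $k$. Points are closed unless
called generic. We write $\PP W$ for the space of lines in a vector space $W$,
$\hat W$ for the completion of $W$ at $0$, and $\hat X_x$ for the completion of
$X$ at $x$.

Following~\cite[II.2]{Kollar}, $\sM$ is an irreducible component of the
normalisation of the scheme of maps $\PP^1\to X$ birational onto their image. We
put $\sM_1=\sM/\Aut(\PP^1,0)$ and $\sM_0=\sM/\Aut(\PP^1)$. Then $\sM_1\to\sM_0$
is a $\PP^1$-bundle, and there is an evaluation map $\ev:\sM_1\to X$.

A map $f:\PP^1\to X$ is \emph{free} if $f^*T_X$ is globally generated. It is
\emph{minimal} if $f^*T_X$ is the sum of $\OO(2)$ and copies of $\OO(1)$ and
$\OO$. We use the following facts from~\cite[II.1, II.3]{Kollar}. At a free map
the scheme of maps is smooth, with tangent space $H^0(f^*T_X)$, and evaluation
is smooth. A general deformation of a free map avoids any given closed subset of
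codimension at least two.

\chapter{Technical tools}\label{chap:tools}

\section{Cominuscule homogeneous varieties}

Write $S=G/P$ with $G$ simple and $P$ a reduced maximal parabolic subgroup,
associated with a simple root $\alpha$ which has coefficient $1$ in the highest
root $\theta$. We recall the standard description of $S$; see~\cite{RRS,CC}
and~\cite[\S2.3]{Gutt}.

The unipotent radical of the opposite parabolic is a vector group $V$. We
identify it with the open cell of $S$ and with the tangent space at the origin.
It has a basis of root vectors $e_\gamma$, where $\gamma$ runs over the roots
with $\alpha$-coefficient $1$. Let $L\subset\GL(V)$ be the image of the Levi
subgroup. It is connected and reductive, it contains the scalars, and its centre
has dimension one.

The variety $Z$ is the $L$-orbit of $[e_\theta]$. It is projective and spans
$\PP V$. Put $m=\dim Z$, so that $m\ge1$. The lines of $S$ meeting the open cell
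are the closures of the affine lines $y+kz$ with $[z]\in Z$. They are minimal
rational curves of anticanonical degree $m+2$. The group $\Pic S$ is generated
by an ample sheaf $\OO_S(1)$ of degree one on lines.

Put $e=e_\theta$, and let $\mu$ be the cocharacter of $L$ induced by the coroot
$\theta^\vee$. A positive root other than $\theta$ pairs with $\theta^\vee$ to
$0$ or $1$. Hence
\[ V=V_2\oplus V_1\oplus V_0,\qquad V_2=ke, \]
where $\mu(\lambda)$ acts on $V_i$ by $\lambda^i$. Put $V'=V_1\oplus V_0$.

\begin{lem}\label{lem:paraboloid}
There is a homogeneous quadratic map $Q:V_1\to V_0$ such that
\[ Z\setminus\PP V'=\{[e+a+Q(a)]\ :\ a\in V_1\}. \]
In particular $\dim V_1=m$.
\end{lem}
\begin{proof}
Let $N\subset L$ be the product of the root groups $U_{-\beta}$, where $\beta$
runs over the roots of $L$ with $\langle\beta,\theta^\vee\rangle=1$. It is the
unipotent radical opposite to the parabolic defined by $\mu$, which fixes $[e]$.
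So $N\cdot[e]$ is dense in $Z$.

The roots $\theta-\beta$ are exactly the weights of $V_1$. Since $\theta+\beta$
is not a root, the element of $U_{-\beta}$ with parameter $c$ sends $e$ to
$e\pm c\,e_{\theta-\beta}$ modulo $V_0$. Thus $N\cdot e$ is the graph of a
polynomial map $Q:V_1\to V_0$. Invariance of $N\cdot[e]$ under $\mu$ makes $Q$
homogeneous of degree two. The graph is closed in $\PP V\setminus\PP V'$, so it
is all of $Z\setminus\PP V'$.
\end{proof}

Fix a Borel subgroup $B\subset L$ containing the maximal torus, whose roots pair
nonnegatively with $\mu$. It preserves the flag
\begin{equation}\label{eq:flag}
V_2\subset V_2\oplus V_1\subset V .
\end{equation}
A character of $B$ is \emph{dominant} if it pairs nonnegatively with the coroots
of $B$. Its \emph{central weight} is the integer $j$ such that it takes the
scalar $\lambda$ to $\lambda^j$.

\begin{lem}\label{lem:positive}
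A dominant character $\chi$ of central weight $j>0$ satisfies
$\langle\chi,\mu\rangle>0$.
\end{lem}
\begin{proof}
For $w$ in the Weyl group of $L$, the difference $\chi-w\chi$ is a sum of roots
of $B$. So $\langle\chi,\mu\rangle\ge\langle\bar\chi,\mu\rangle$, where
$\bar\chi$ is the average of the $w\chi$. The centre of $L$ has dimension one,
so $\bar\chi$ is a rational multiple of $\det_V$. Restricting to scalars gives
$\bar\chi=(j/n)\det_V$. Therefore
$\langle\chi,\mu\rangle\ge j(m+2)/n>0$.
\end{proof}

\section{Formal arcs}

\subsection{The space of germs}

\begin{defn}
A \emph{germ} is a $V'$-valued power series in variables $y\in V$, $a\in V_1$
and a scalar variable $s$, of the form
\[ A(y,a,s)=s\,\bigl(a+q(y,a)\bigr)+O(s^2), \]
where $q$ takes values in $V_0$ and $q(0,a)$ has no terms of degree less than
two. Its \emph{second fundamental form} $\II(A)$ is the quadratic part of
$q(0,a)$. The \emph{flat germ} is $A_0=s\,(a+Q(a))$.
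\end{defn}

A germ stands for the family of arcs
\begin{equation}\label{eq:arcs}
s\longmapsto y+se+A(y,a,s).
\end{equation}
The arc with parameters $(y,a)$ starts at $y$ in the direction $e+a+q(y,a)$. Let
$\sR$ be the polynomial ring on the undetermined coefficients of $A$. Germs are
the $k$-points of $\Spec\sR$.

Let $\Gamma$ be the group of automorphisms of $\hat V$ whose linear part
preserves the flag~\eqref{eq:flag}. It is the inverse limit of its groups of
finite jets. Let $U\subset\Gamma$ be the subgroup acting trivially on the graded
pieces of the flag. The jet quotients of $U$ are connected and unipotent. The
subgroup $H=BU$ has connected solvable jet quotients.

Given $g\in\Gamma$, apply $g^{-1}$ to the arcs~\eqref{eq:arcs}. The new starting
point and the $V_1$-component of the new normalised direction are power series
in $(y,a)$. They have no constant term and an invertible linear part, so they
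can serve as new parameters. Reparametrising each arc by the increment of its
$e$-coordinate, we obtain a germ $A\cdot g$. This is a right action.

Each coefficient of $A\cdot g$ is a regular function of finitely many
coefficients of $A$ and a finite jet of $g$. Hence the action
$(g\cdot P)(A)=P(A\cdot g)$ makes $\sR$ a \emph{rational} $\Gamma$-module: it is
a union of finite-dimensional algebraic representations of jet quotients.

\begin{lem}\label{lem:weights}
\begin{enumerate}
\item The scalars define a grading of $\sR$ by nonnegative integers. The part of
weight zero is generated by the coefficients of $q(0,a)$.
\item $\II(A\cdot g)=\II(A)$ if $g\in U$ or $g=\mu(\lambda)$.
\item The orbit $A_0\cdot U$ is stable under $H$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) For a scalar $\lambda$ we have
$(A\cdot\lambda)(y,a,s)=\lambda^{-1}A(\lambda y,a,\lambda s)$. So a coefficient
of a monomial of degree $i$ in $y$ and $l\ge1$ in $s$ has weight $i+l-1$.

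(2) The series $q(0,a)$ describes the formal subvariety $c=q(0,a)$ of $\PP V$ in
the coordinates $[e+a+c]$. The linear part of an element of $U$ changes $a$ on
this subvariety by terms of order at least two, and $c$ by terms of order at
least three. The element $\mu(\lambda)^{-1}$ replaces $(a,c)$ by
$(\lambda a,\lambda^2c)$. Neither change affects the quadratic part.

(3) The group $B$ is linear and preserves $Z$ and $[e]$, so it fixes $A_0$. Thus
$A_0\cdot U=A_0\cdot H$.
\end{proof}

\subsection{The orbit of the flat germ}

Let $I\subset\sR$ be the ideal of functions vanishing on $A_0\cdot U$. It is
stable under $H$, and in particular homogeneous. The next lemma is a version of
the closed orbit result of~\cite[\S2.1]{Gutt}.

\begin{lem}\label{lem:orbit}
If every element of $I$ vanishes at a germ $A$, then $A\in A_0\cdot U$.
\end{lem}
\begin{proof}
Write $\sR$ as an increasing union of finitely generated $U$-stable subalgebras
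$\sR_i$. Choose a cofinal sequence of jet quotients $U_i$ of $U$ such that $U$
acts on $\sR_i$ through $U_i$. Orbits of a unipotent group on an affine variety
are closed~\cite[Theorem~2]{Rosenlicht}. Hence the set $T_i$ of elements of
$U_i$ carrying $A_0$ to $A$ in $\Spec\sR_i$ is nonempty. It is a coset of a
closed subgroup.

For fixed $i$, the images of the $T_l$, $l\ge i$, in $T_i$ form a decreasing
sequence of cosets of closed subgroups. This sequence is eventually constant. By
the Mittag-Leffler condition $\varprojlim T_i$ is nonempty, and any of its
elements carries $A_0$ to $A$.
\end{proof}

\section{Rational curves}

From now on $X$ is a nonsingular projective variety with a family $\sM$ modelled
on $S$. We do not restrict the Picard number until Section~\ref{sec:conclusion}.

\subsection{The tangent map}

\begin{lem}\label{lem:spread}
There is a dense open $X^\circ\subset X$ for which $\sU^\circ=\ev^{-1}(X^\circ)$
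has the following properties.
\begin{enumerate}
\item $\sU^\circ$ is smooth and proper over $X^\circ$, and the tangent map
$\tau:\sU^\circ\to\PP T_{X^\circ}$ is a closed immersion.
\item For $x\in X^\circ$, the fibre $Z_x\subset\PP T_{X,x}$ of its image is
projectively equivalent to $Z$.
\item Every curve $f$ in $\sU^\circ$ satisfies
\begin{equation}\label{eq:splitting}
f^*T_X\simeq\OO(2)\oplus\OO(1)^m\oplus\OO^{n-m-1}.
\end{equation}
\end{enumerate}
\end{lem}
\begin{proof}
The image of $\sM_{1,\eta}$ is smooth over $k(X)$, hence normal. The finite
birational tangent map is therefore an isomorphism onto it. Spreading out gives
(1). The projective equivalence is defined over a finite extension of $k(X)$,
hence over some variety dominating $X$. This gives (2).

Let $f$ represent a point of $\sU^\circ$ over $x$. Evaluation at $0$ is a smooth
map $\sM\to X$ near $f$, and it factors through the scheme of maps. So
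$H^0(f^*T_X)\to T_{X,x}$ is surjective and $f$ is free. The tangent space to the
fibre of $\sU^\circ$ is then $H^0(f^*T_X(-1))$ modulo the Lie algebra of
$\Aut(\PP^1,0)$.

Sections vanishing to order two at $0$ lie in the kernel of $d\tau$, which is
zero. Such sections therefore come from that Lie algebra, and
$h^0(f^*T_X(-2))=1$. Thus $f$ is minimal. The number of summands $\OO(1)$ is the
dimension of the fibre, which is $m$.
\end{proof}

Let $\sK\subset\sM_0$ be the open set of curves satisfying~\eqref{eq:splitting},
and $\sU\subset\sM_1$ its preimage. Thus $\sU\supset\sU^\circ$ contains each of
these curves with \emph{every} choice of marked point. The map $\ev:\sU\to X$ is
smooth of relative dimension $m$. The curves in $\sK$ are immersions, since the
differential of $f$ maps $T_{\PP^1}$ isomorphically onto the summand $\OO(2)$.

\subsection{Charts}

The splitting~\eqref{eq:splitting} gives canonical subbundles
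$\OO(2)\subset\OO(2)\oplus\OO(1)^m$. For $u\in\sU$ with $\ev(u)=x$, denote their
fibres at the marked point by $F_2\subset F_1\subset T_{X,x}$. The tangent space
at $u$ to the fibre of $\ev$ consists of the sections of the normal bundle which
vanish at the marked point. The differential of $\tau$ takes such a section to
its first derivative. It is therefore an isomorphism onto $\Hom(F_2,F_1/F_2)$.
In particular, for $u\in\sU^\circ$ the space $F_1$ is the affine tangent space
of $Z_x$ at $\tau(u)$.

\begin{defn}
A \emph{chart} at $u\in\sU$ is an isomorphism $\varphi:\hat V\to\hat X_x$ whose
differential takes the flag~\eqref{eq:flag} to $F_2\subset F_1\subset T_{X,x}$.
Its \emph{graded frame} $\gr\,\varphi$ is the induced isomorphism of associated
graded spaces.
\end{defn}

In a chart, a point of $\hat\sU_u$ has a marked point $y$ and a direction
$[e+a+c]$, with $a\in V_1$ and $c\in V_0$. By the description of $d\tau$, the
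functions $(y,a)$ are formal coordinates on $\hat\sU_u$, and $c$ vanishes to
order two in $a$ when $y=0$. Writing the branches of the curves at their marked
points in the form~\eqref{eq:arcs} therefore defines a germ $A(u,\varphi)$. It
satisfies
\[ A(u,\varphi\circ g)=A(u,\varphi)\cdot g,\qquad g\in\Gamma. \]

The construction works in families. If $u$ and $\varphi$ depend regularly on a
point of a variety, then so do the coefficients of $A(u,\varphi)$. Using \'etale
coordinates on $X$, a regular family of graded frames lifts, locally on the
parameter space, to a regular family of charts.

Two charts at $u$ have the same graded frame exactly when they differ by an
element of $U$. By Lemma~\ref{lem:weights}, $\II(A(u,\varphi))$ depends only on
$u$ and $\gr\,\varphi$.

\chapter{The flatness theorem}\label{chap:flat}

\section{The setup}

\begin{defn}
A pair $(u,\varphi)$, with $u\in\sU^\circ$ and $\varphi$ a chart at $u$, is
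\emph{admissible} if $\II(A(u,\varphi))=Q$. It is \emph{adapted} if $d\varphi$
maps $Z$ onto $Z_x$, where $x=\ev(u)$.
\end{defn}

For an adapted pair we have $q(0,a)=Q(a)$, so adapted pairs are admissible.
Since $L$ is transitive on $Z$, every $u\in\sU^\circ$ belongs to an adapted
pair.

\begin{lem}\label{lem:adapted}
If $(u,\varphi)$ is admissible, then $(u,\varphi\circ g)$ is adapted for some
$g\in U$. The set of admissible pairs is stable under $H$.
\end{lem}
\begin{proof}
Let $(u,\psi)$ be adapted. Regard $h=(\gr\,\psi)^{-1}\gr\,\varphi$ as a graded
linear automorphism of $V$. Then $\psi\circ h$ and $\varphi$ have the same
graded frame, so $(u,\psi\circ h)$ is admissible.

In the chart $\psi\circ h$ the variety $Z_x$ becomes $h^{-1}Z$. Since $h$ is
graded, this is the closure of the graph of a homogeneous quadratic map.
Admissibility says that this map is $Q$. Hence $h^{-1}Z=Z$, and
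$(u,\psi\circ h)$ is adapted. This proves the first claim.

The group $B$ preserves adapted pairs and normalises $U$, while $U$ preserves
admissible pairs. The second claim follows.
\end{proof}

\section{Vanishing of semi-invariants}

We consider a function $P\in\sR$ and a character $\chi$ of $H$, trivial on $U$,
such that
\begin{equation}\label{eq:eigen}
P\bigl(A(u,\varphi\circ h)\bigr)=\chi(h)\,P\bigl(A(u,\varphi)\bigr)
\end{equation}
for all $h\in H$ and all admissible $(u,\varphi)$. We assume that $P$ is nonzero
on the germ of some admissible pair $(u_0,\varphi_0)$. By
Lemma~\ref{lem:adapted} we may take this pair to be adapted. Put $x=\ev(u_0)$.

\subsection{Curves through a fixed point}

\begin{lem}\label{lem:dominant}
The restriction of $\chi$ to $B$ is dominant.
\end{lem}
\begin{proof}
For $g\in L$, let $u_g$ be the point of $\sU^\circ$ over $x$ with tangent
direction $d\varphi_0(g[e])$. By Lemma~\ref{lem:spread} it exists, is unique,
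and depends regularly on $g$. The pair $(u_g,\varphi_0\circ g)$ is adapted. So
\[ \xi(g)=P\bigl(A(u_g,\varphi_0\circ g)\bigr) \]
is a regular function on $L$, with $\xi(1)\ne0$.

For $b\in B$ we have $u_{gb}=u_g$, and therefore $\xi(gb)=\chi(b)\xi(g)$. The
right translates of $\xi$ span a finite-dimensional $L$-module in which $\xi$ is
a $B$-eigenvector of weight $\chi$. The weight of such a vector is dominant, in
any characteristic~\cite[II.2]{Jantzen}.
\end{proof}

\subsection{Points along a fixed curve}

\begin{lem}\label{lem:line}
We have $\langle\chi,\mu\rangle\le0$.
\end{lem}
\begin{proof}
Let $f:\PP^1\to X$ be the curve of $u_0$. For $w\in\AA^2\setminus\{0\}$, let
$u_w\in\sU$ be this curve marked at $[w]$. Choose $w_0$ with $u_{w_0}=u_0$.

The graded pieces of the canonical filtration of $f^*T_X$ are isomorphic to
$V_i\otimes\OO(i)$ for $i=2,1,0$. A vector $w$ is a basis of the fibre of
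$\OO(-1)$ at $[w]$, so it trivialises the fibre of every $\OO(i)$ there. After
choosing isomorphisms with the $V_i\otimes\OO(i)$, we obtain a graded frame
$\phi(w)$ at $u_w$, depending regularly on $w$, with
\begin{equation}\label{eq:homog}
\phi(\lambda w)=\phi(w)\circ\mu(\lambda)^{-1}.
\end{equation}
We choose the isomorphisms so that $\phi(w_0)=\gr\,\varphi_0$.

The second fundamental form in the frame $\phi(w)$ is a regular function of $w$.
By~\eqref{eq:homog} and Lemma~\ref{lem:weights}(2), it is invariant under
scaling of $w$. It is therefore constant, and equal to its value $Q$ at $w_0$.

Locally on $\AA^2\setminus\{0\}$, lift $\phi(w)$ to a regular family of charts
$\varphi_w$, and form the regular function $P(A(u_w,\varphi_w))$. On the dense
open set where $u_w\in\sU^\circ$, the pair $(u_w,\varphi_w)$ is admissible. On
that set~\eqref{eq:eigen} shows that the function does not depend on the lift.
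The local functions thus glue to a regular function $\zeta$ on all of
$\AA^2\setminus\{0\}$.

On the same dense open set, \eqref{eq:eigen} and~\eqref{eq:homog} give
\[ \zeta(\lambda w)=\lambda^{-\langle\chi,\mu\rangle}\zeta(w). \]
Since $\zeta(w_0)\ne0$, the function $\zeta$ is a nonzero global section of
$\OO_{\PP^1}(-\langle\chi,\mu\rangle)$.
\end{proof}

\section{Flatness}

\begin{pro}\label{pro:flat}
The germ of every admissible pair lies in $A_0\cdot U$.
\end{pro}
\begin{proof}
Let $J\subset\sR$ be the ideal of functions vanishing on the germs of all
admissible pairs. It is $H$-stable by Lemma~\ref{lem:adapted}. By
Lemma~\ref{lem:orbit}, it suffices to show that $I\subset J$.

Suppose not. Then $I/(I\cap J)$ is a nonzero rational $H$-module. By the
Lie--Kolchin theorem it contains an eigenvector. Its character $\chi$ is trivial
on $U$, because the jet quotients of $U$ are unipotent. Let $j$ be the central
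weight of $\chi$. As $I$ and $J$ are homogeneous, the eigenvector is represented
by an element $P\in I$ which is homogeneous of weight $j$. In particular
$j\ge0$. This function satisfies~\eqref{eq:eigen}, and is nonzero on the germ of
some adapted pair $(u_0,\varphi_0)$.

If $j=0$, then by Lemma~\ref{lem:weights}(1) the function $P$ depends only on
$q(0,a)$. This series equals $Q(a)$ both for $A(u_0,\varphi_0)$ and for $A_0$.
So $P(A(u_0,\varphi_0))=P(A_0)=0$, a contradiction.

Hence $j>0$. Lemmas~\ref{lem:dominant} and~\ref{lem:positive} now give
$\langle\chi,\mu\rangle>0$, which contradicts Lemma~\ref{lem:line}.
\end{proof}

For $a\in V_1$ write $z(a)=e+a+Q(a)$.

\begin{thm}\label{thm:flat}
For every $x\in X^\circ$ there is an isomorphism $\varphi:\hat V\to\hat X_x$
with the following properties.
\begin{enumerate}
\item Over $T=\Spec k[[y]]$, the differential of $\varphi$ identifies
$Z\times T$ with the pullback of $\sU^\circ$.
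\item Over $V_1\times T$, the branch of the $\sM$-curve with marked point
$\varphi(y)$ and direction $d\varphi(z(a))$ is $s\mapsto\varphi(y+s\,z(a))$.
\end{enumerate}
\end{thm}
\begin{proof}
Choose $u\in\sU^\circ$ over $x$. By Proposition~\ref{pro:flat} there is a chart
$\varphi$ at $u$ with $A(u,\varphi)=A_0$.

Use $d\varphi$ to view the pullback of $\sU^\circ$ as a closed subscheme of
$\PP V\times T$. It is smooth and proper over $T$ with connected fibres, hence
integral. It has the same completion at $([e],0)$ as the integral closed
subscheme $Z\times T$. So the two coincide, which is (1).

Over $V_1\times T$ the branches can be parametrised by the increment of their
$e$-coordinate. Their coefficients then lie in $k[V_1]\otimes k[[y]]$, which
embeds in $k[[y,a]]$. In the latter ring they agree with those of the straight
arcs, because $A(u,\varphi)=A_0$. This is (2).
\end{proof}

\chapter{The recognition theorem}\label{chap:rec}

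\section{Algebraisation}

Fix $x\in X^\circ$ and an isomorphism $\varphi$ as in Theorem~\ref{thm:flat}. We
show that $\varphi$ is the completion of a rational map $S\dashrightarrow X$.

\subsection{Continuation along a line}

Fix $a_0\in V_1$. Let $R$ be the completed local ring of $V'\times V_1$ at
$(0,a_0)$, with tautological point $(y',a)$.

\begin{lem}\label{lem:moebius}
The formal arc $s\mapsto\varphi(y'+s\,z(a))$ over $R$ is the completion at $s=0$
of a morphism $\PP^1_R\to X$, where $s$ is the affine coordinate on $\PP^1_R$.
This morphism is a family of curves in $\sK$.
\end{lem}
\begin{proof}
By Theorem~\ref{thm:flat}, the marked point $\varphi(y')$ and the direction
$d\varphi(z(a))$ define an $R$-point of $\sU$. A $\PP^1$-bundle with a section
over $R$ is trivial. We thus obtain $F:\PP^1_R\to X$, with an affine coordinate
$r$ vanishing at the marked point, such that
\begin{equation}\label{eq:reparam}
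\varphi\bigl(y'+s\,z(a)\bigr)=F\bigl(r(s)\bigr).
\end{equation}
Here $r(s)\in sR[[s]]$ has an invertible linear coefficient. We must show that
$s$ is a fractional linear function of $r$.

The normal bundle $\sN$ of $F$ is $\OO(1)^m\oplus\OO^{n-m-1}$, because this is
true on the closed fibre and that bundle has no nontrivial deformations. Each
continuous $k$-derivation $\partial$ of $R$, applied to $F$, gives a global
section $J_\partial$ of $\sN$. By~\eqref{eq:reparam}, the restriction of
$J_\partial$ to the formal arc is the class of
$d\varphi\bigl(\partial y'+s\,\partial z(a)\bigr)$.

Let $\partial_1$ be differentiation in $a$ along a nonzero vector of $V_1$, and
put $v=\partial_1z(a)\in V'\otimes R$. Let $\partial_0$ be the derivation with
$\partial_0y'=v$ and $\partial_0a=0$. Then along the formal arc
\[ J_{\partial_1}=s\,J_{\partial_0}. \]
The reduction of $v$ is a nonzero vector of $V'$, so it is not proportional to
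$z(a_0)$. Hence some component of $J_{\partial_0}$ is a unit at $r=0$.

All components of global sections of $\sN$ are polynomials in $r$ of degree at
most one. Comparing the chosen components gives $s=cr/(d+d'r)$ with
$c,d,d'\in R$ and $d$ a unit. The coefficient $c$ is also a unit, since $s$ is a
formal coordinate.
\end{proof}

\subsection{Separate rationality}

The next lemma is a formal version of the classical fact that a separately
rational function is rational; compare~\cite[Chapter~IX]{BM}.

\begin{lem}\label{lem:separate}
Let $h\in k[[y_1,\dots,y_n]]$. Suppose that for each $i$ there is a power series
$D_i$ with $D_i(0)\ne0$ such that $D_i$ and $D_ih$ are both polynomials in
$y_i$, with coefficients power series in the other variables. Then $h$ is a
rational function.
\end{lem}
\begin{proof}
We use induction on $n$, the case $n=1$ being clear. Expand
$h=\sum_lh_ly_n^l$. For $i<n$, let $D_{i,0}$ be the restriction of $D_i$ to
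$y_n=0$. Expanding $D_ih$ in powers of $y_n$ shows successively that
$D_{i,0}^{\,l+1}h_l$ is a polynomial in $y_i$. By induction each $h_l$ lies in
$K=k(y_1,\dots,y_{n-1})$.

Write $D_n=\sum_{\nu=0}^dc_\nu y_n^\nu$. For all large $l$ we have
$\sum_\nu c_\nu h_{l-\nu}=0$. This is a homogeneous linear system in the $c_\nu$
with coefficients in $K$. It has a nonzero solution in an extension field of
$K$, so it has a nonzero solution $(c'_\nu)$ in $K$. Then
$(\sum_\nu c'_\nu y_n^\nu)\,h$ lies in $K[y_n]$.
\end{proof}

\begin{pro}\label{pro:rational}
There is a rational map $\Psi:S\dashrightarrow X$ whose completion at $0\in V$
is $\varphi$. It is \'etale on its whole domain of definition $S^\circ$. A
general line of $S$ lies in $S^\circ$, and the restriction of $\Psi$ to it is a
curve in $\sK$.
\end{pro}
\begin{proof}
Since $Z$ is irreducible and spans $\PP V$, we can choose a basis
$z(a_1),\dots,z(a_n)$ of $V$. Let $y_1,\dots,y_n$ be the dual coordinates.

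Write a given $h\in\OO_{X,x}$ as $\sigma/\sigma_0$, where $\sigma,\sigma_0$ are
sections of an ample invertible sheaf and $\sigma_0(x)\ne0$. Apply
Lemma~\ref{lem:moebius} at $a_i$, and set $a=a_i$. The pullbacks of $\sigma$ and
$\sigma_0$ to the projective line are polynomials in $s$. Their coefficients are
power series on $V$ which are constant in the direction $z(a_i)$, that is, power
series in the $y_l$ with $l\ne i$. Also, $s$ differs from $y_i$ by a linear form
in these variables. So $\varphi^*h$ satisfies the hypothesis of
Lemma~\ref{lem:separate}.

Consequently $\varphi^*$ maps $\OO_{X,x}$ into
$k(V)\cap\hat\OO_{V,0}=\OO_{V,0}$. This defines $\Psi$, which is regular and
\'etale at $0$.

The complement of $S^\circ$ has codimension at least two, so a general line lies
in $S^\circ$. The functions $(y',a)$ are coordinates on an open subset of the
space of lines, so $\Spec R$ dominates that space. By Lemma~\ref{lem:moebius},
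$\Psi$ restricts on the generic line, and hence on a general line, to a curve in
$\sK$.

Lines and curves in $\sK$ both have anticanonical degree $m+2$. The Jacobian of
$\Psi$ is therefore a nonzero section of an invertible sheaf on $S^\circ$ of
degree zero on lines. Since $\Pic S^\circ=\Pic S$ is generated by $\OO_S(1)$,
this sheaf is trivial. The Jacobian is then a nonzero constant, and $\Psi$ is
\'etale on $S^\circ$.
\end{proof}

\section{Conclusion}\label{sec:conclusion}

Assume now that $X$ has Picard number $1$. Let $\pi:X'\to X$ be the
normalisation of $X$ in $k(S)$. By Zariski's Main Theorem, the \'etale map
$\Psi$ identifies $S^\circ$ with an open subset of $X'$.

\begin{lem}\label{lem:codim}
The complement of $S^\circ$ in $X'$ has codimension at least two.
\end{lem}
\begin{proof}
Put $Y=\sU\times_XX'$. The map $\sU\to X$ is smooth with geometrically
irreducible generic fibre, so $Y$ is irreducible of dimension $n+m$.

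Let $\sL_1$ be the variety of pairs $(\ell,t)$, where $\ell\subset S^\circ$ is a
line on which $\Psi$ restricts to a curve in $\sK$, and $t\in\ell$. It also has
dimension $n+m$. The natural map $\sL_1\to Y$ is injective, because $\Psi$ is
\'etale and a line is determined by a point and a direction. So it is dominant,
and the complement of its image is contained in a closed subset of dimension at
most $n+m-1=\dim\sK$.

Let $f:\PP^1\to X$ be a general curve in $\sK$. The fibre of $Y\to\sK$ over it
is $\PP^1\times_XX'$. This fibre has pure dimension one, and all but finitely
many of its points come from $\sL_1$. Take such a point $(\ell,t)$ on a given
irreducible component. The line $\ell$ defines a section of
$\PP^1\times_XX'\to\PP^1$ through this point. The projection is \'etale there,
so the component is that section. It follows that $\pi^{-1}(f(\PP^1))$ is a
union of lines contained in $S^\circ$.

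Suppose $E\subset X'\setminus S^\circ$ is a prime divisor. Its image is a
divisor in $X$, which is ample because the Picard number is $1$. So $\pi(E)$
meets $f(\PP^1)$, and $E$ meets $\pi^{-1}(f(\PP^1))\subset S^\circ$. This is a
contradiction.
\end{proof}

\begin{thm}\label{thm:recognition}
Let $k$ be an algebraically closed field of any characteristic, and $S$ a
cominuscule homogeneous variety over $k$ of dimension at least two. Let $X$ be a
nonsingular projective variety of Picard number $1$, with a family of rational
curves $\sM$ modelled on $S$. Then there is an isomorphism $S\to X$ identifying
the family of lines with $\sM$.
\end{thm}
\begin{proof}
The normal projective varieties $S$ and $X'$ share the open subset $S^\circ$. By
Lemma~\ref{lem:codim} its complement has codimension at least two in both. Let
$\mathcal A$ be an ample invertible sheaf on $X$. Then $\pi^*\mathcal A$ is
ample on $X'$, and its restriction to $S^\circ$ is $\OO_S(d)$ for some $d>0$.
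The two section rings agree, so $X'=S$.

Thus $\Psi$ is a finite morphism defined on all of $S$, and it is \'etale by
Proposition~\ref{pro:rational}. Euler characteristics are multiplicative in
finite \'etale covers, so
\[ 1=\chi(S,\OO_S)=\deg\Psi\cdot\chi(X,\OO_X). \]
Hence $\deg\Psi=1$ and $\Psi$ is an isomorphism. It takes a general line to an
$\sM$-curve. Both families are irreducible components of the space of rational
curves, so they correspond.
\end{proof}

For lines, the hypothesis reduces to the shape of the VMRT alone.

\begin{cor}\label{cor:lines}
Let $X\subset\PP^N_k$ be a nonsingular projective variety of Picard number $1$,
and let $\Sigma\subset\PP T_{X,\eta}$ be the scheme of lines in $X$ through its
generic point. Suppose that some irreducible component of $\Sigma$, with its
reduced structure, becomes projectively equivalent to $Z\subset\PP V$ over an
algebraic closure of $k(X)$. Then $X\simeq S$.
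\end{cor}
\begin{proof}
The component determines a dominating irreducible component $\sM$ of the space
of lines on $X$. Lines are unramified and are determined by a point and a
direction. So the tangent map of $\sM_{1,\eta}$ is the normalisation map of the
given component, and it is finite and birational. Thus $\sM$ is modelled on $S$,
and Theorem~\ref{thm:recognition} applies.
\end{proof}

\end{document}
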